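# Beyond box averages: upper bounds on the critical two-point function for long-range percolation on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider long-range percolation on $\mathbb Z^d$ with kernel $J(x)\ge c\|x\|^{-d-\alpha}$, where $0<\alpha<d$. Hutchcroft proved that the critical two-point function has sum $O(r^\alpha)$ over a box of radius $r$. We prove that
$$\sum_{x\in S}\mathbf P_{\beta_c}(0\leftrightarrow x)\preceq |S|^{\alpha/d}$$
for *every* finite set $S$. It follows that the triangle condition holds when $\alpha<d/3$, with no upper bound or regularity assumption on $J$. When $J(x)\asymp\|x\|^{-d-\alpha}$ and $\alpha>d-1$, we also prove the conjectured pointwise bound $\|x\|^{-d+\alpha}$ up to a power of $\log\|x\|$. In two dimensions, the conjectured pointwise exponent is thereby established as an upper bound for all $0<\alpha<2$.

## 1 Introduction

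Fix $d\ge1$ and a summable **kernel** $J:\mathbb Z^d\to[0,\infty)$ with $J(x)=J(-x)$ and $J(0)=0$. In **long-range percolation** at parameter $\beta$, each pair $\{x,y\}$ is independently an open edge with probability $p(y-x)=1-e^{-\beta J(y-x)}$. Let $K_x$ be the cluster of $x$, let $K=K_0$, and let $\beta_c$ be the threshold for the existence of infinite clusters.

We write $\tau(x,y)$ and $\tau(x,y,z)$ for the probabilities that the listed points lie in one cluster. We put $\tau(x)=\tau(0,x)$ and $\chi=\sum_x\tau(x)$, adding a subscript $\beta$ when needed. Recall that $\chi<\infty$ for $\beta<\beta_c$ [1, 7], and that $\tau_\beta(x)$ is left-continuous in $\beta$. Throughout, $\|\cdot\|$ is the $\ell^\infty$ norm, $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$, and $\preceq,\succeq,\asymp$ denote relations holding up to positive constants.

**The two-point function.** Suppose that $J(x)\asymp\|x\|^{-d-\alpha}$. Following Sak [16], one expects $\tau_{\beta_c}(x)$ to be of order $\|x\|^{-d+\alpha}$, as on the hierarchical lattice, when $\alpha$ is below a crossover value. Above that value the model should be effectively short-range, with faster decay. Using only the lower bound on $J$, Hutchcroft [11] proved for all $0<\alpha<d$ that
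$$\sum_{x\in\Lambda_r}\tau_{\beta_c}(x)\preceq r^\alpha. \tag{1.1}$$
Bäumler and Berger [5] gave a matching lower bound for $\alpha<1$.

The estimate (1.1) does not prevent $\tau$ from concentrating on a thin subset of a box, and so does not control the triangle diagram. Problem 4.3 of [11] asks for the triangle condition when $\alpha<d/3$ under the same hypotheses. Problem 4.4 asks, when $J(x)\asymp\|x\|^{-d-\alpha}$, for the pointwise bound
$$\tau_{\beta_c}(x)\preceq\|x\|^{-d+\alpha}, \tag{1.2}$$
which is conjectured in [13] for every $\alpha<d$.

The bound (1.2) was proved for $\alpha<1$ in [12]. For sufficiently regular kernels it was proved in [14] under a correlation length condition, which is verified there when $\alpha<1$ and when $\alpha\le d/3$ with $\alpha<2$. The lace expansion gives it for spread-out models above the upper critical dimension [6]. All these results need two-sided control of $J$, and none reaches the low-dimensional, effectively short-range regime.

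**Our results.** Our main theorem replaces the box in (1.1) by an arbitrary set, for the whole range of $\alpha$ and under a weaker hypothesis.

**Theorem 1.1.** *Let $0<\alpha<d$ and $c>0$, and suppose that*
$$\sum_{x\notin S}J(x)\ge c|S|^{-\alpha/d}\qquad\text{for every finite nonempty }S\subseteq\mathbb Z^d. \tag{1.3}$$
*Then there is a constant $A$, depending only on $\alpha/d$, such that for every finite $S\subseteq\mathbb Z^d$,*
$$\sum_{x\in S}\tau_{\beta_c}(x)\le\frac{A}{c\beta_c}|S|^{\alpha/d}.$$

**Remark 1.2.** The hypothesis $J(x)\succeq\|x\|^{-d-\alpha}$ of [11] implies (1.3), and taking $S=\Lambda_r$ recovers (1.1). The theorem says that the $n$th largest value of $\tau_{\beta_c}$ is $O(n^{-1+\alpha/d})$, so that (1.2) holds *after rearrangement*. Without an upper bound on $J$, the bound (1.2) itself is false: adding $k^{-2}$ to $J(\pm2^ke_1)$ for each $k\ge1$ forces $\tau_{\beta_c}(2^ke_1)\succeq k^{-2}$.

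Let $\nabla_\beta=\sum_{x,y}\tau_\beta(0,x)\tau_\beta(x,y)\tau_\beta(y,0)$ be the triangle diagram, whose finiteness at $\beta_c$ implies mean-field critical behaviour [3, 4]. The first part of the following corollary solves [11, Problem 4.3].

**Corollary 1.3.** *Assume (1.3). If $\alpha<d/3$ then $\nabla_{\beta_c}<\infty$. If $\alpha=d/3$ then $\nabla_\beta\preceq\log(2\chi_\beta)$ for $\beta<\beta_c$.*

**Pointwise estimates.** Our second theorem assumes nothing about the correlation length.

**Theorem 1.4.** *Let $d\ge2$ and $d/3<\alpha<d$, and suppose that $J(x)\asymp\|x\|^{-d-\alpha}$.*

1. *If $\alpha>d-1$, there is a constant $C$ such that $\tau_{\beta_c}(x)\preceq\|x\|^{-d+\alpha}(\log2\|x\|)^C$ for all $x\ne0$.*
2. *If $\alpha\le d-1$, then $\tau_{\beta_c}(x)\le\|x\|^{-1+o(1)}$ as $x\to\infty$.*

For $d=2$, this and [12] give $\tau_{\beta_c}(x)\le\|x\|^{-2+\alpha+o(1)}$ for every $0<\alpha<2$. This includes the range $\alpha>43/24$, where short-range behaviour is predicted. We do not prove the full conjecture (1.2): part 1 loses a logarithmic factor, and part 2 has the conjectured exponent only when $\alpha=d-1$.

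**About the proof.** We use no hierarchical decomposition. The main tool is a second-moment reversal of the BK inequality, valid on every graph. It shows that averaging a potential $\tau*f$ over one long edge cannot decrease its maximum by more than a constant factor, provided that such edges are plentiful. One application gives Theorem 1.1. Exchanging the unexplored parts of two configurations is a technique we take from Gladkov [9], whose three-point inequality we also use. The randomly ordered search on a graph of degree three is as in Feng [8].

For Theorem 1.4 we show that a typical open path is either nearly one-dimensional or passes through boxes where its cluster is large. The smoothing inequality then shows that such a path attracts a large independent cluster. Feng's path comparison [8], which builds on the gluing problem of Kozma and Nitzan [15], converts this into a pointwise bound. Theorem 1.1 does not depend on [8].

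## 2 Proof of the main theorem

### 2.1 Reversing the BK inequality

**Proposition 2.1.** *Consider independent bond percolation on a countable graph with edge probabilities $p(a,b)$. Let $u,v$ be vertices and let $0\le w(a,b)\le p(a,b)$ be weights on ordered pairs of distinct vertices. Abbreviate $w=w(a,b)$ and $w'=w(a',b')$, and set*
$$m=\sum_{a,b}w\,\tau(u,a)\tau(b,v),$$
$$D_1=\sum_{a,b,a',b'}ww'\,\tau(u,a)\tau(b,a')\tau(b',v),\qquad D_2=\sum_{a,b,a',b'}ww'\,\tau(u,a,a')\tau(b,b',v).$$
*Then $m^2\le36\,\tau(u,v)\,(m+D_1+D_2)$.*

*Proof.* By monotone convergence we may assume that the graph is finite. Replace each vertex by a path of edges that are open with probability one, attaching each original edge to its own vertex of the path. Attach pendant vertices in the same way. Without changing any connection probability, we thus arrange that all degrees are at most three and that $u$, $v$, the tails $a$ and the heads $b$ are distinct leaves. (A vertex with several roles receives one leaf for each.)

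Explore the cluster of $u$ in the configuration $\omega$ by depth-first search. At each new vertex, the at most two remaining edges are ordered uniformly at random. Let $y_1=u,y_2,\dots$ be the vertices in order of discovery and let $U_t=\{y_1,\dots,y_t\}$. Let $\mathcal F_t$ be the information revealed when $y_t$ is reached, before its edges are ordered. Write $\omega_t$ for $\omega$ with all edges meeting $U_t$ closed, and define
$$P_t(b,v)=\{b\leftrightarrow v\text{ in }\omega_{t-1}\text{ but not in }\omega_t\},\qquad M_t(a)=\mathbf P(u\leftrightarrow a\mid\mathcal F_t).$$
Sums over $t$ stop when the search ends.

Let $\eta$ be an independent copy of $\omega$, and obtain $\eta_t$ by closing the edges meeting the same set $U_t$. Given $\mathcal F_t$, the configurations $\omega_{t-1}$ and $\eta_{t-1}$ have the same law. Moreover, $b$ is separated from $v$ in $\eta_t$ for the first time at most once. Hence, for any event $H$ and any increasing event $L$,
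$$\sum_t\mathbf E\big[\mathbf P(H\mid\mathcal F_t)\,\mathbf 1(P_t(b,v),\ \omega_{t-1}\in L)\big]\le\mathbf P(H)\,\mathbf P(\{b\leftrightarrow v\}\cap L). \tag{2.1}$$
Take $H=\{u\leftrightarrow a\}$ and $L$ trivial. The only pairs $(\omega,\eta)$ counted on the right but not on the left are those in which $b\leftrightarrow v$ in $\eta$ off the entire cluster of $u$ in $\omega$. This gives the identity
$$\tau(u,a)\tau(b,v)=\sum_t\mathbf E\big[M_t(a)\mathbf 1(P_t(b,v))\big]+\mathbf P(u\leftrightarrow a,\ b\leftrightarrow v,\ a\nleftrightarrow b).$$
Summing against $w$ splits $m$ as $m_1+m_2$.

*The term $m_2$.* In the original graph, let $X$ be the sum of $w(a,b)/p(a,b)$ over the open pivotal edges for $\{u\leftrightarrow v\}$, each oriented from $u$ towards $v$. Opening the edge $\{a,b\}$ shows that $m_2\le\mathbf EX$. Pivotal edges are crossed in a definite order, so the BK inequality gives $\mathbf EX^2\le m+2D_1$. Since $X$ vanishes off $\{u\leftrightarrow v\}$, Cauchy–Schwarz gives
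$$m_2^2\le\tau(u,v)(m+2D_1). \tag{2.2}$$

*The term $m_1$.* Since $b$ and $v$ are leaves, on $P_t(b,v)$ the vertex $y_t$ has two open edges leading to the distinct clusters of $b$ and $v$ in $\omega_t$. Let $R_t(b)\subseteq P_t(b,v)$ be the event that the edge leading to $b$ is examined first. Put
$$\xi=\sum_t\sum_{a,b}w\,M_t(a)\mathbf 1(R_t(b)).$$
Then $\mathbf E\xi=m_1/2$, and $\xi$ vanishes off $\{u\leftrightarrow v\}$. We claim that
$$\sum_{t\le t'}\mathbf E\big[M_t(a)\mathbf 1(R_t(b))\,M_{t'}(a')\mathbf 1(P_{t'}(b',v))\big]\le\tau(u,a,a')\tau(b,b',v)+2\tau(u,a)\tau(b,a')\tau(b',v). \tag{2.3}$$
Given this, $\mathbf E\xi^2\le2D_2+4D_1$, so that $m_1^2\le4\tau(u,v)(2D_2+4D_1)$. Together with (2.2), this proves the proposition.

To prove (2.3), let $\mathcal G$ be the information revealed once the search has finished with the first edge of $y_t$, and let $W$ be the set of vertices discovered through that edge. On $R_t(b)$, the set $W$ is the cluster of $b$ in $\omega_t$. If also $P_{t'}(b',v)$ holds with $t'>t$, then $y_{t'}$ is a descendant of $y_t$ discovered after $W$. In this case
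$$M_{t'}(a')\le M_t(a')+N_{t,t'},\qquad\text{where }N_{t,t'}=\mathbf P(a'\leftrightarrow y_t\text{ in }\omega_{t-1}\mid\mathcal F_{t'}).$$
Indeed, follow an open path from $a'$ until it first meets $U_{t'}$. If it ends in $U_{t'}\setminus U_{t-1}$, then $a'\leftrightarrow y_t$ in $\omega_{t-1}$. Otherwise it avoids $U_{t'}\setminus U_{t-1}$, and so uses no edge examined between times $t$ and $t'$. Such a path exists with conditional probability at most $M_t(a')$.

We now bound the resulting three contributions to (2.3).

- *The term $M_t(a')$, including the diagonal $t'=t$.* The events $P_{t'}(b',v)$ with $t'\ge t$ are disjoint, and each implies that $b'\leftrightarrow v$ in $\omega_{t-1}$. By Harris' inequality, $M_t(a)M_t(a')\le\mathbf P(u\leftrightarrow a,\ u\leftrightarrow a'\mid\mathcal F_t)$. So (2.1) bounds this contribution by $\tau(u,a,a')\tau(b,b',v)$.

- *The term $N_{t,t'}$ when $a'\in W$.* Here $\{b\leftrightarrow a'\}$ and $\{b'\leftrightarrow v\}$ occur disjointly in $\omega_{t-1}$. Bounding $N_{t,t'}\le1$ and using (2.1) and BK gives $\tau(u,a)\tau(b,a')\tau(b',v)$.

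- *The term $N_{t,t'}$ when $a'\notin W$.* Apply (2.1) conditionally on $\mathcal G$ to the remainder of the search. This bounds the conditional expectation of $\sum_{t'}N_{t,t'}\mathbf 1(P_{t'}(b',v))$ by $\mathbf P(a'\leftrightarrow y_t\text{ in }\omega_{t-1}\mid\mathcal G)\,\tau(b',v)$. If $b\in W$, $a'\notin W$ and $a'\leftrightarrow y_t$ in $\omega_{t-1}$, then $P_t(b,a')$ holds. A further application of (2.1), with $a'$ in place of $v$, gives $\tau(u,a)\tau(b,a')\tau(b',v)$. ∎

### 2.2 Smoothing by long edges

We return to $\mathbb Z^d$ with $\beta<\beta_c$. Gladkov [9] proved that bond percolation on any graph satisfies
$$\tau(x,y,z)^2\le8\,\tau(x,y)\tau(y,z)\tau(z,x). \tag{2.4}$$
By Cauchy–Schwarz it follows that
$$\sum_z\tau(x,y,z)\le\sqrt8\,\chi\sqrt{\tau(x,y)}. \tag{2.5}$$
For summable $f\ge0$, define $\Phi(f)=\|\tau*f\|_\infty$.

**Proposition 2.2 (Smoothing inequality).** *There is a universal constant $C_0$ with the following property. Let $\beta<\beta_c$, let $q$ be a symmetric probability measure on $\mathbb Z^d$, and let $\lambda>0$ satisfy $\lambda q\le p$. Then for every summable $f\ge0$,*
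$$\Phi(f)\le C_0\Big(\Phi(f*q)+\frac{\|f\|_\infty}{\lambda}\Big).$$

*Proof.* Normalize so that $\|f\|_\infty=1$. Fix $u$, take $w(a,b)=\lambda f(a)q(b-a)$, and put $I=\lambda(\tau*f)(u)$. Take square roots in Proposition 2.1, sum over $v$, and apply Cauchy–Schwarz. Since $\sum_vm=I\chi$, we obtain
$$I^2\chi\le36\sum_v(m+D_1+D_2).$$
Directly from the definition, $\sum_vD_1\le\chi I\lambda\Phi(f*q)$. By (2.4), (2.5) and Cauchy–Schwarz,
$$\begin{aligned}\sum_vD_2&\le8\chi\Big[\sum ww'\,\tau(u,a)\tau(a,a')\Big]^{1/2}\Big[\sum ww'\,\tau(u,a')\tau(b,b')\Big]^{1/2}\\&\le8\chi I\lambda\sqrt{\Phi(f)\Phi(f*q*q)}.\end{aligned}$$
Use $\Phi(f*q*q)\le\Phi(f*q)$, divide by $\chi I\lambda$, and take the supremum over $u$. This gives
$$\Phi(f)\le36\Big(\lambda^{-1}+\Phi(f*q)+8\sqrt{\Phi(f)\Phi(f*q)}\Big).$$
The claim follows since $\Phi(f)<\infty$. ∎

### 2.3 Sums over arbitrary sets

*Proof of Theorem 1.1.* Fix $0<\beta<\beta_c$, and let $B$ be the supremum of $|S|^{-\alpha/d}\sum_{x\in S}\tau(x)$ over finite nonempty sets $S$. Then $1\le B\le\chi<\infty$.

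Let $|S|=n$, let $L$ be an integer to be chosen, and put
$$N=Ln,\qquad\lambda=\tfrac12\min\{c\beta N^{-\alpha/d},N\},\qquad t=\lambda/N\le\tfrac12.$$
We claim that $\sum_x\min\{p(x),t\}\ge\lambda$. This is clear if $p\ge t$ at $N$ or more points. Otherwise $\beta J/2\le p<t$ outside some set of $N$ points, and the claim follows from (1.3).

Let $q$ be the probability measure proportional to $\min\{p,t\}$. Then $\lambda q\le p$ and $q\le1/N$. Consequently $\|\tau*q\|_\infty$ is at most the average of the $N$ largest values of $\tau$, which is at most $BN^{\alpha/d-1}$. Proposition 2.2 with $f=\mathbf 1_S$ gives
$$\sum_{x\in S}\tau(x)\le C_0\Big(nBN^{\alpha/d-1}+\frac{2N^{\alpha/d}}{c\beta}+\frac2N\Big)\le C_0n^{\alpha/d}\Big(3L^{\alpha/d-1}B+\frac{2L^{\alpha/d}}{c\beta}\Big).$$
Choose $L$ so that $3C_0L^{\alpha/d-1}\le1/2$. Taking the supremum over $S$ yields $B\le4C_0L^{\alpha/d}/(c\beta)$. In particular $\beta_c<\infty$, and the theorem follows on letting $\beta\uparrow\beta_c$. ∎

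*Proof of Corollary 1.3.* Let $\beta<\beta_c$. List the support of $\tau$ in decreasing order of $\tau$, and cut the list into consecutive sets $S_i$ of size $2^i$. The maximum $t_i$ of $\tau$ on $S_i$ satisfies
$$t_i\preceq2^{-i(1-\alpha/d)}\qquad\text{and}\qquad t_i\le2^{-i}\chi.$$
The set $S_i\times S_j\times S_l$ contains at most $2^{i+j}$ triples summing to zero. Hence
$$\nabla_\beta\le6\sum_{i\le j\le l}2^{i+j}t_it_jt_l\preceq\sum_{l\ge0}\min\big\{2^{l(3\alpha/d-1)},\ \chi2^{l(2\alpha/d-1)}\big\}.$$
This is bounded uniformly in $\beta$ when $\alpha<d/3$, and is $O(\log2\chi)$ when $\alpha=d/3$. ∎

## 3 Pointwise estimates

We now work under the hypotheses of Theorem 1.4 and fix $\beta\in[\beta_c/2,\beta_c)$, so that $p(x)\asymp\|x\|^{-d-\alpha}$. No constant will depend on $\beta$. Fix $s\in(0,1)$ with $s\ne d-\alpha$, and put
$$\zeta=\min\{s,d-\alpha\},\qquad\theta=\frac{d-\alpha}{d+\alpha}<\frac12.$$
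We will prove that
$$\tau(x)\preceq\|x\|^{-\zeta}(\log2\|x\|)^C. \tag{3.1}$$
Both parts of Theorem 1.4 follow by taking $s$ close to $1$ and letting $\beta\uparrow\beta_c$.

### 3.1 The tail of the volume

We first need a volume bound with exponent $\theta$, which is shown in [14] to be the exact exponent under the correlation length condition. The proof adapts the two-ghost argument [2, 10], in a form close to that of [17], by applying it only to edges between vertices that already lie in moderately large clusters.

**Lemma 3.1.** *We have $\mathbf E[|K|\wedge n]\preceq n^{1-\theta}$ for every $n>0$.*

*Proof.* Let $A=\sup_{n>0}n^{\theta-1}\mathbf E[|K|\wedge n]\in[1,\infty)$, so that $\mathbf P(|K|\ge t)\le At^{-\theta}$ for all $t>0$. Choose $n$ attaining at least half of the supremum. Declare each vertex a *ghost* independently with probability $1-e^{-1/n}$, and let $M$ be the probability that $K$ contains a ghost. Then $An^{-\theta}/4\le M\le An^{-\theta}$.

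Let $\delta>0$ be a small constant, on which implicit constants will not depend. Put
$$n_0=\delta n,\qquad M_0=An_0^{-\theta},\qquad\lambda=\frac1{4An_0^{1-\theta}}.$$
We may assume that $n_0\ge1$ and that $\lambda$ is smaller than a given constant, since otherwise $A$ is bounded. Choose $r\asymp\lambda^{-1/\alpha}$ such that $\rho:=\lambda/|\Lambda_r|$ is at most $p(x)$ for all $x\in\Lambda_r\setminus\{0\}$. Write $\omega$ as the union of independent configurations $\omega^0$ and $\omega^1$, where $\omega^1$ contains each edge of length at most $r$ with probability $\rho$.

Call a vertex *big* if its $\omega^0$-cluster has at least $n_0$ vertices. Call an edge of length at most $r$ *special* if both its endpoints are big.

If $0$ is not big but is connected to a ghost, then its $\omega^0$-cluster either contains a ghost or has an $\omega^1$-edge leading to one off that cluster. The probability of this is at most $An_0^{1-\theta}(1/n+\lambda M)$, which is at most $M/2$ for small $\delta$. Let $E_y$ be the event that $0$ and $y$ are big and lie in distinct clusters, both containing ghosts. Harris' inequality and Theorem 1.1 give
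$$\frac1{|\Lambda_r|}\sum_{y\in\Lambda_r}\mathbf P(E_y)\ge\frac{M^2}4-Cr^{\alpha-d}. \tag{3.2}$$

For $e=\{0,y\}$, let $N_e$ be the number of clusters that meet $e$ and contain a ghost. Comparing the two values of $\omega^1(e)$ gives
$$\rho\,\mathbf P(E_y)=\mathbf E\big[\mathbf 1(e\text{ special})(\rho-\omega^1(e))N_e\big].$$
Let $Z$ be the sum of $\rho-\omega^1(e)$ over the special edges meeting $K$. Sum the last display over $y$, and share the contribution of each cluster equally among its vertices. By translation invariance,
$$\frac\lambda{|\Lambda_r|}\sum_{y\in\Lambda_r}\mathbf P(E_y)\le2\,\mathbf E\frac{|Z|}{|K|\vee n}. \tag{3.3}$$

To bound $Z$, explore $K$ one $\omega^0$-cluster at a time. As long as fewer than $N$ vertices have been found, reveal the $\omega^1$-edges meeting the newest cluster. Given $\omega^0$, the revealed terms of $Z$ form a martingale, which ends at $Z$ if $|K|<N$. Its variance is at most $\rho$ times the expected number of special edges revealed.

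Whenever the edges at a vertex are revealed, fewer than $N$ of its potential neighbours have been found. Each of the others is big with probability at most $M_0$, conditionally on the exploration so far. Therefore
$$\mathbf E[Z^2;|K|<N]\le\lambda\big(M_0+N/|\Lambda_r|\big)AN^{1-\theta}.$$
Apply Cauchy–Schwarz on $\{N/2\le|K|<N\}$ and sum over dyadic $N$. Since $0<\theta<1/2$, we get
$$\mathbf E\frac{|Z|}{|K|\vee n}\preceq A\sqrt\lambda\sum_N\frac{N^{1/2-\theta}(M_0+Nr^{-d})^{1/2}}{N\vee n}\preceq M\sqrt\lambda\,\big(M_0/n+r^{-d}\big)^{1/2}.$$
Now $M_0/(\lambda n)\asymp\delta^{1-2\theta}M^2$ and $r^{-d}/\lambda\asymp r^{\alpha-d}$. Thus (3.2) and (3.3) yield
$$M^2\preceq\delta^{1/2-\theta}M^2+Mr^{(\alpha-d)/2}+r^{\alpha-d}.$$
For small $\delta$ this gives $M\preceq r^{(\alpha-d)/2}\preceq n_0^{-\theta}$, and hence $A\preceq\delta^{-\theta}$. ∎

### 3.2 Good and bad paths

Let $k$ be a large integer and $\varepsilon\in(0,1]$ a small constant, both to be chosen in Lemma 3.2. Put $\ell=\lceil k^s\rceil$ and $r_j=k^j$. For a finite set $\gamma\subseteq\mathbb Z^d$ and a point $z\in\gamma$, we make two definitions.

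- The point $z$ is **$j$-fat** if, with probability at least $1/2$, at least $\varepsilon r_j^{(d+\alpha)/2}$ vertices are connected to $\gamma$ inside $z+\Lambda_{r_j}$.
- The point $z$ is **$j$-good** if it is $j$-fat, or if $j\ge1$ and $z+\Lambda_{r_j}$ contains $\ell$ points of $\gamma$ that are $(j-1)$-good and at mutual distances greater than $4r_{j-1}$.

These are deterministic properties of $\gamma$, and they persist when $\gamma$ is enlarged. Every point of $\gamma$ is $0$-fat. We apply the definitions to the vertex sets of paths, which are always self-avoiding but need not be open.

The **weight** of a family $\mathcal S$ of paths starting at $0$ is
$$\mathcal W(\mathcal S)=\sum_y\mathbf P(\text{some path of }\mathcal S\text{ ending at }y\text{ is open}).$$
Weight is subadditive, and is unchanged by reversing all paths and translating them back to $0$. By BK, it is submultiplicative under self-avoiding concatenation.

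**Lemma 3.2.** *We can choose $k$ and $\varepsilon$ so that the following holds. For every $j\ge0$ and $1\le\rho\le r_j$ there is a family $\mathcal S_j(\rho)$ of weight at most $\rho/(8r_j)$ containing an initial segment of every path $\gamma$ such that:*

- *$\gamma$ starts at $0$ and ends on first leaving $\Lambda_{r_j}$;*
- *all edges of $\gamma$ have length at most $\rho$;*
- *$0$ is not $j$-good for $\gamma$.*

*Proof.* Put $n=\lceil\alpha\rceil+1$ and $H=4n+2$. Since $s<1$, we may choose $k$ with $k/\ell\ge H+8$. We induct on $j$, taking $\mathcal S_0(\rho)=\varnothing$. For $j\ge1$, write $r=r_j$ and $r'=r_{j-1}$.

Let $\mathcal T$ be the family of paths from $0$ inside $\Lambda_r$ for which $0$ is not $j$-fat, and let $V=\varepsilon r^{(d+\alpha)/2}$. Fix $y$, and condition on the first open path of $\mathcal T$ ending at $y$ in some fixed order. The remaining edges are then conditioned on a decreasing event. By Harris' inequality, the cluster of $0$ inside $\Lambda_r$ has fewer than $V$ vertices with conditional probability at least $1/2$. Summing over $y$ and using Lemma 3.1 gives
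$$\mathcal W(\mathcal T)\le2\,\mathbf E[|K|\wedge V]\preceq\varepsilon^{1-\theta}r^\alpha. \tag{3.4}$$

Let $\gamma$ be as in the statement. Its $(j-1)$-good points in $\Lambda_r$ are covered by fewer than $\ell$ boxes of radius $4r'$. Hence some interval $(t,t+Hr')\subseteq(0,r)$ contains the norm of none of these points. Let $\pi$ be a subpath of $\gamma$ from $\{\|\cdot\|\le t\}$ to $\{\|\cdot\|\ge t+Hr'\}$ whose interior vertices have norms in this interval. Let $e$ be the longest edge of $\pi$. Every initial segment of $\gamma$ ending before $e$ is crossed belongs to $\mathcal T$.

If $e$ is longer than $r'$, we use the initial segment of $\gamma$ ending with $e$. These segments form a family of weight $O(\mathcal W(\mathcal T)r'^{-\alpha})$, and they are needed only if $\rho>r'$.

Otherwise the length of $e$ lies in $(h/2,h]$ for some $h=2^{-i}r'$ with $1\le h<2\rho$. One of the two pieces of $\pi\setminus e$ has its endpoints more than $2nr'$ apart. Follow this piece away from $e$. Its edges have length at most $h$, and no interior vertex of $\pi$ is $(j-1)$-good. By induction we can therefore cut off $n$ successive translates of paths in $\mathcal S_{j-1}(h)$, since each moves a distance at most $2r'$.

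Thus $\gamma$ has an initial segment consisting of a path of $\mathcal T$ followed by one of two things: the edge $e$ and then $n$ such paths, or $n$ such paths reversed and then $e$. For given $h$, these segments form a family of weight $O(\mathcal W(\mathcal T)h^{-\alpha}(h/r')^n)$.

Let $\mathcal S_j(\rho)$ be the union of all these families. Since $n\ge\alpha+1$, summing over $h$ and using (3.4) gives
$$\mathcal W(\mathcal S_j(\rho))\preceq\mathcal W(\mathcal T)\,r'^{-\alpha}\frac\rho{r'}\preceq\varepsilon^{1-\theta}k^{\alpha+1}\frac\rho r.$$
The implicit constants do not depend on $j$ or $\varepsilon$, so a small enough $\varepsilon$ completes the induction. ∎

### 3.3 The cluster of a good path

From now on constants may depend on $k$ and $\varepsilon$.

**Lemma 3.3.** *Let $R\ge1$, and let $\mu$ be a probability measure with $\mu(x+\Lambda_t)\preceq(t/R)^s$ for all $x$ and all $t\ge1$. Then $\Phi(\mu)\preceq R^{-\zeta}(\log2R)^{C_1}$ for some constant $C_1$.*

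*Proof.* We may assume that $R>4$. Define $t_0=2$ and $t_{i+1}^\alpha=R^{s-\zeta}t_i^{d-s}$.

If $s>d-\alpha$, then $t_{i+1}/R=(t_i/R)^{(d-s)/\alpha}$, with exponent less than one. If $s<d-\alpha$, then $t_{i+1}=t_i^{(d-s)/\alpha}$, with exponent greater than one. In either case, the first $N$ with $t_N\ge R/2$ is $O(\log\log R)$.

Let $q_i$ be uniform on $\Lambda_{t_i}\setminus\{0\}$, and put $f_i=\mu*q_1*\dots*q_i$. Convolutions commute, so the hypothesis gives $\|f_i\|_\infty\preceq R^{-s}t_i^{s-d}$ uniformly in $i$. Proposition 2.2, with $q=q_{i+1}$ and $\lambda\asymp t_{i+1}^{-\alpha}$, gives
$$\Phi(f_i)\le C_0\Phi(f_{i+1})+CR^{-\zeta}.$$
Finally, $\Phi(f_N)\le\|\tau*q_N\|_\infty\preceq t_N^{\alpha-d}\preceq R^{-\zeta}$ by Theorem 1.1. Iterating $N$ times proves the lemma. ∎

Write $\kappa(R)=R^{\zeta/2}(\log2R)^{-C_1/2}$.

**Lemma 3.4.** *If $0$ is $j$-good for a finite set $\gamma$, then $\sum_y\mathbf P(\gamma\leftrightarrow y)\succeq\kappa(r_j)\chi$.*

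*Proof.* Put $R=r_j$ and $\kappa=\kappa(R)$. Unfolding the definition of goodness produces an $\ell$-ary tree of good points whose leaves are fat. Assign to each node of scale $r$ the box of radius $2r$ around it. The boxes of the children of a node are disjoint and are contained in the box of that node.

Let $z_i$ be the leaves and $\rho_i$ their scales. Set
$$B_i=z_i+\Lambda_{\rho_i},\qquad A_i=z_i+(\Lambda_{2\rho_i}\setminus\Lambda_{\rho_i}).$$
All these sets are disjoint. Give a leaf at depth $g$ the mass $m_i=\ell^{-g}\le(\rho_i/R)^s$, and spread this mass uniformly over $A_i$. This defines a probability measure $\mu$.

We check that $\mu$ satisfies the hypothesis of Lemma 3.3. Given $1\le t\le R$, let $r$ be the least scale with $r\ge t$. The nodes of scale $r$ and the leaves of larger scale have disjoint boxes, and $x+\Lambda_t$ meets at most $2^d$ of them. A node of scale $r$ carries mass at most $(r/R)^s\preceq(t/R)^s$. A larger leaf contributes $O((\rho_i/R)^s(t/\rho_i)^d)$, which is also $O((t/R)^s)$. Thus $\Phi(\mu)\preceq\kappa^{-2}$.

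Let $H_i$ be the event that at least $\varepsilon\rho_i^{(d+\alpha)/2}$ vertices are connected to $\gamma$ inside $B_i$. Define
$$F_y=\kappa\sum_im_i\mathbf 1(H_i)\frac{|K_y\cap A_i|}{|A_i|}\le\kappa\,\mu(K_y).$$
By Harris' inequality, $\sum_y\mathbf EF_y\ge\kappa\chi/2$. By (2.5) and Jensen's inequality,
$$\sum_y\mathbf EF_y^2\preceq\kappa^2\chi\sum_{b,b'}\mu(b)\mu(b')\sqrt{\tau(b,b')}\le\kappa^2\chi\sqrt{\Phi(\mu)}\preceq\kappa\chi. \tag{3.5}$$

Next, $\kappa m_i\preceq\rho_i^{\zeta/2}\le\rho_i^{(d-\alpha)/2}$. Hence, on $H_i$ and for each $b\in A_i$,
$$\frac{\kappa m_i}{|A_i|}\preceq\rho_i^{(d+\alpha)/2}\rho_i^{-d-\alpha}\preceq\sum_{a\in B_i}\mathbf 1(a\leftrightarrow\gamma\text{ in }B_i)\,p(b-a).$$
It follows that
$$\begin{aligned}\mathbf E[F_y;\gamma\nleftrightarrow y]&\preceq\sum_i\sum_{a\in B_i,\,b\in A_i}p(b-a)\,\mathbf P(a\leftrightarrow\gamma\text{ in }B_i,\ b\leftrightarrow y,\ \gamma\nleftrightarrow y)\\&\le\mathbf P(\gamma\leftrightarrow y).\end{aligned} \tag{3.6}$$
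For the last inequality, open the edge $\{a,b\}$. It becomes pivotal for $\{\gamma\leftrightarrow y\}$, with $a$ joined to $\gamma$ inside $B_i$. At most one open edge has this property. Indeed, if there were two, a path from $\gamma$ to $y$ could reach the later one inside its own box and so avoid the earlier one.

Write $Q=\sum_y\mathbf P(\gamma\leftrightarrow y)$. Splitting $\mathbf EF_y$ according to whether $\gamma\leftrightarrow y$, and using (3.5), (3.6) and Cauchy–Schwarz, we get $\kappa\chi\preceq Q+\sqrt{\kappa\chi Q}$. Hence $Q\succeq\kappa\chi$. ∎

### 3.4 Proof of the pointwise bound

We use the following form of Feng's inequality.

**Theorem 3.5 (Feng [8]).** *Consider independent bond percolation on a finite graph, and let $o\ne x$ be vertices. Using extra randomness, one can choose an open path $\Gamma$ from $o$ to $x$ on the event $\{o\leftrightarrow x\}$ such that, for every vertex $y$ and every possible value $\gamma$ of $\Gamma$,*
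$$\mathbf P(o\nleftrightarrow y\mid\Gamma=\gamma)\le\mathbf P(\gamma\nleftrightarrow y)^{1/3}.$$
*In particular, $\mathbf P(o\leftrightarrow y\mid\Gamma=\gamma)\ge\frac13\mathbf P(\gamma\leftrightarrow y)$.*

This is the conditional estimate established in the proof of [8, Theorem 2], with $A=\{x\}$ and $T=\{y\}$. The path there lives in an auxiliary graph of degree three and does not depend on $T$. We take its loop-erased projection, which can only increase the right-hand side.

*Proof of Theorem 1.4.* Let $\|x\|\ge4$, and choose $R=r_j$ with $\|x\|/(4k)<R\le\|x\|/4$. Let $b(x)$ be the probability that there is an open path from $0$ to $x$ for which $0$ is not $j$-good. Put $h(t)=\sup_{\|z\|\ge t}\tau(z)$.

Follow such a path until it first leaves $\Lambda_R$. By BK and Theorem 1.1, the probability that it uses an edge longer than $R$ in doing so is at most
$$\sum_{a\in\Lambda_R}\tau(a)\sum_{\|z\|>R}p(z)\tau(x-a-z)\preceq R^\alpha\sum_{i\ge0}(2^iR)^{-d-\alpha}(2^iR)^\alpha\preceq R^{\alpha-d}.$$
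Otherwise, by Lemma 3.2, it has an initial segment in $\mathcal S_j(R)$ ending in $\Lambda_{2R}$. Applying BK again gives
$$b(x)\le\tfrac18h(\|x\|/2)+CR^{\alpha-d}. \tag{3.7}$$

Now apply Theorem 3.5 in $\Lambda_n$ with $o=0$, sum over $y$, and keep only the paths $\Gamma$ for which $0$ is $j$-good. Goodness depends only on $\Gamma\cap\Lambda_{2R}$, which takes finitely many values. We may therefore let $n\to\infty$ and apply Lemma 3.4. Together with (2.5), this gives
$$(\tau(x)-b(x))\,\kappa(R)\chi\preceq\sum_y\tau(0,x,y)\preceq\chi\sqrt{\tau(x)}.$$
Thus $\tau(x)\le2b(x)+C\kappa(R)^{-2}$. Combining this with (3.7), we obtain
$$h(t)\le\tfrac14h(t/2)+Ct^{-\zeta}(\log2t)^{C_1}\qquad\text{for }t\ge4.$$
Since $h\le1$ and $\zeta<1$, iterating this inequality proves (3.1). ∎

## 4 Open problems

**The logarithm.** The logarithmic factor in Theorem 1.4 arises only from the $O(\log\log R)$ applications of Proposition 2.2 in Lemma 3.3.

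**Problem 4.1.** Does Proposition 2.2 hold in the form $\Phi(f)\le(1+\epsilon)\Phi(f*q)+\epsilon^{-C}\|f\|_\infty/\lambda$ for every $\epsilon\in(0,1/2)$?

**The remaining values of $\alpha$.** The restriction $\alpha>d-1$ appears because we only show that paths are nearly one-dimensional, and Lemma 3.3 gives the exponent $d-\alpha$ only for measures of dimension greater than $d-\alpha$. For smaller $\alpha$, it seems necessary to rule out strongly anisotropic clusters by other means.

**Problem 4.2.** Prove (1.2), even up to subpolynomial factors, for $d\ge3$ and all $\alpha<d-1$.
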